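# Wasserstein proximal maps are nonexpansive

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Wasserstein proximal map (one JKO step) of a proper lower semicontinuous functional that is $\lambda$-convex along generalized geodesics is $(1+\lambda\tau)^{-1}$-Lipschitz. The constant is sharp. This answers, for this class of functionals, a question that goes back to Ambrosio, Gigli and Savaré. No regularity or special form of the functional is assumed, and the underlying space may be a separable Hilbert space or a nonnegatively curved manifold. We also prove a firm nonexpansiveness inequality, and show that the theorem applies to entropy, porous medium energies and density constraints on every compact symmetric space. Finally, we show that the $W_p$-projection onto $\{\rho\le1\}$ is nonexpansive only for $p=2$.

## 1. Introduction

For a functional $F$ on the quadratic Wasserstein space $(\mathcal P_2(X),W)$ and a step $\tau>0$, put

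$$
\Phi(\mu,\rho)=\tau F(\rho)+\tfrac12W^2(\mu,\rho),\qquad J\mu=J_\tau\mu=\operatorname*{argmin}_\rho\Phi(\mu,\rho).
$$

In a Hilbert space, the proximal map of a convex function is 1-Lipschitz. Whether this holds in Wasserstein space was asked by Ambrosio, Gigli and Savaré [2, Remark 4.0.5(c)], and again in [3, 7, 8]. Displacement convexity alone is not enough [7, 10]. The natural hypothesis is convexity along generalized geodesics, on which the Wasserstein theory of [2] is built.

### Previous results

For functionals convex along generalized geodesics, the best results known to us are the following.

* Ambrosio–Gigli–Savaré [2, Lemma 4.2.4] and Carlen–Craig [3] proved contraction inequalities with additional energy or slope terms. These terms do not vanish as $W(\mu,\nu)\to0$.
* Di Marino, Farinelli and Naldi [7], extending a result of Roudneff-Chupin, proved that $J$ is locally $\frac12$-Hölder.

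Nonexpansiveness was known under stronger convexity assumptions: total convexity, by work of Cavagnari, Savaré and Sodini (see [7]), and convexity along two-base generalized geodesics [7]. Both assumptions exclude the entropy in dimension at least two.

Very recently, Han and Zhu [10] used a second-variation calculus to prove nonexpansiveness for specific families on $\mathbb R^d$. These include a class of internal energies satisfying McCann's condition, spatially dependent versions of them, and the projection onto $\{\rho\le1\}$. They also showed that nonexpansiveness of the entropy step fails on closed Ricci-flat manifolds that are not flat.

### Setting

Throughout, $X$ is either a separable Hilbert space, with $\exp_yu=y+u$, or a complete connected Riemannian manifold with nonnegative sectional curvature. For a random tangent vector $U$, write $\|U\|=(\mathbb E|U|^2)^{1/2}$. Let $D(F)=\{F<\infty\}$.

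**Definition.** $F$ is *$\lambda$-convex along generalized geodesics with base $\mu$* if the following holds. For all $\rho_0,\rho_1\in D(F)$ there is a random triple $(Y,U_0,U_1)$, with $U_i\in T_YX$, such that

$$
Y\sim\mu,\qquad \exp_YU_i\sim\rho_i,\qquad \|U_i\|=W(\mu,\rho_i),\tag{1.1}
$$

and the laws $\rho_t$ of $\exp_Y((1-t)U_0+tU_1)$ satisfy

$$
F(\rho_t)\le(1-t)F(\rho_0)+tF(\rho_1)-\tfrac\lambda2t(1-t)\|U_0-U_1\|^2,\qquad 0\le t\le1.\tag{1.2}
$$

In a Hilbert space this is the usual definition [2, §9.2]. Only one such triple is required for each pair $\rho_0,\rho_1$.

### Results

**Theorem 1.** Let $F:\mathcal P_2(X)\to(-\infty,\infty]$ be proper and $W$-lower semicontinuous. Let $\mathcal C\subset\mathcal P_2(X)$ be a set in which any two points are joined by a geodesic contained in $\mathcal C$. Suppose that $F$ is $\lambda$-convex along generalized geodesics with every base in $\mathcal C$, and that $1+\lambda\tau>0$.

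Then $J\mu$ exists and is unique for every $\mu\in\overline{\mathcal C}$, and

$$
W(J\mu,J\nu)\le\frac{W(\mu,\nu)}{1+\lambda\tau}\qquad(\mu,\nu\in\overline{\mathcal C}).\tag{1.3}
$$

If $1+2\lambda\tau\ge0$, then also

$$
(1+2\lambda\tau)\,W^2(J\mu,J\nu)+\big(W(\mu,J\mu)-W(\nu,J\nu)\big)^2\le W^2(\mu,\nu).\tag{1.4}
$$

There are three useful choices of $\mathcal C$.

1. If all bases are allowed, as in [7], take $\mathcal C=\mathcal P_2(X)$.
2. If bases are restricted to $D(F)$, as in [2], take $\mathcal C=D(F)$. Inequality (1.2) with base $\rho_0$ supplies the required geodesics. Outside $\overline{D(F)}$, the map $J$ can then be multivalued and discontinuous [7], so this restriction on the inputs cannot be dropped.
3. On $\mathbb R^d$ or a compact manifold, take the absolutely continuous measures. The conclusion then holds on all of $\mathcal P_2(X)$.

For $F(\rho)=\frac\lambda2\int|x|^2d\rho$, the map $J$ is the dilation by $(1+\lambda\tau)^{-1}$, so (1.3) is sharp.

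The theorem covers sums of McCann internal energies with nonsmooth convex potential and interaction energies. It also covers the relative entropy with respect to any log-concave probability measure on an infinite-dimensional Hilbert space. See [2, §§9.3–9.4] for the convexity of these functionals.

Our second result verifies the hypothesis on curved spaces. These include spheres, Grassmannians, and compact Lie groups with bi-invariant metrics.

**Theorem 2.** Let $M$ be a compact connected Riemannian symmetric space with normalized volume $m$ and $\mathrm{Ric}\ge\kappa\ge0$. Let $\Theta:[0,\infty)\to(-\infty,\infty]$ be convex, lower semicontinuous and superlinear, with $\Theta(0)=0$ and $\Theta(1)<\infty$. Suppose that $\Psi(z)=e^{-z}\Theta(e^z)$ is convex. Put $F(fm)=\int\Theta(f)\,dm$, and $F=\infty$ on measures that are not absolutely continuous.

Then (1.3) and (1.4) hold on all of $\mathcal P_2(M)$, for every $\tau>0$, with $\lambda=0$. For $\Theta(r)=r\log r$ they hold with $\lambda=\kappa/3$.

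Other examples are $\Theta(r)=r^\alpha$ with $\alpha>1$, and the constraint $f\le C$ with $C\ge1$.

Our last result concerns the $W_p$-projection $P_p$ onto $\{\rho\in\mathcal P_p(\mathbb R^d):\rho\le1\}$. Adve and Mészáros [1] showed that it is single-valued, and that for $d\ge2$ it fails to be nonexpansive when $p$ is close to $1$. They asked whether a restriction on $p$ is necessary. They also gave counterexamples for large $p$ on suitable convex subdomains.

**Theorem 3.** For every $d\ge1$ and every $p\in(1,\infty)\setminus\{2\}$, the map $P_p$ fails to be $W_p$-nonexpansive.

### The idea

We follow the strategy that Huang and Liu [11] used for the porous medium equation. They move the input along an optimal path, control the variation of the output by an adjoint estimate, and conclude with a Hamilton–Jacobi inequality.

The following formal computation is motivation only. Let $T$ be the optimal map from $J\mu$ to $\mu$. The adjoint of the linearization of $J$ sends a test gradient $\nabla\psi$ to $\nabla\phi$, where

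$$
\nabla\psi=v+\tau\mathcal Hv,\qquad v=\nabla\phi\circ T,
$$

and $\mathcal H$ is the second variation of $F$ under displacements. For the porous medium energy, $\langle\mathcal Hv,v\rangle$ is given by the matrix form of [11] at $p=2$, evaluated on $Dv$. The same fields $v$ appear in [10]. Now

$$
\mathrm{id}+\varepsilon v=(T^{-1}+\varepsilon\nabla\phi)\circ T,
$$

so $v$ is tangent to a generalized geodesic with base $\mu$. The adjoint estimate should therefore hold for every $F$ that is convex along these curves.

For a general $F$, none of these derivatives need exist. We replace the adjoint solution by the optimality gap of a fixed competitor $\sigma$,

$$
G_\sigma(\mu)=\Phi(\mu,\sigma)-\min_\rho\Phi(\mu,\rho).
$$

We show that it satisfies the Hamilton–Jacobi inequality $(1+\lambda\tau)|\nabla G_\sigma|^2\le2G_\sigma$ along geodesics. Integrating this through a square root, in the spirit of Otto and Villani [14], gives the theorem.

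## 2. Proof of Theorem 1

Put $a=1+\lambda\tau>0$. We use two standard facts.

**(T)** If $u,w\in T_yX$ and $|u|=d(y,\exp_yu)$, then $d(\exp_yu,\exp_yw)\le|u-w|$.

This is trivial in a Hilbert space. On a manifold it is Toponogov's hinge theorem [4, Theorem 2.2]. By (1.1), the vectors $U_i$ satisfy its hypothesis almost surely.

**(G)** Let $(\mu_s)_{0\le s\le1}$ be a constant-speed geodesic of length $L$. For each $s$ there is a random pair $(Y,V)$ with $V\in T_YX$, $\|V\|=L$, and $\exp_Y(hV)\sim\mu_{s+h}$ whenever $s+h\in[0,1]$.

See [2, Theorem 7.2.2] and [16, Corollary 7.22].

The first lemma is the usual strong convexity argument, as in [2, §4.1].

**Lemma 4.** For $\mu\in\mathcal C$, the minimizer $J\mu$ exists and is unique. Let $\sigma\in D(F)$, and let $(Y,U_0,U_1)$ satisfy (1.1) and (1.2) with $\rho_0=J\mu$ and $\rho_1=\sigma$. Then

$$
G_\sigma(\mu)\ge\tfrac a2\|U_0-U_1\|^2\ge\tfrac a2W^2(J\mu,\sigma).\tag{2.1}
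$$

*Proof.* For any $\rho_0,\rho_1\in D(F)$, take a triple as in the definition and put $D=\|U_0-U_1\|$. By (T), $W(\rho_0,\rho_t)\le tD$. Also

$$
W^2(\mu,\rho_t)\le\|(1-t)U_0+tU_1\|^2=(1-t)\|U_0\|^2+t\|U_1\|^2-t(1-t)D^2.
$$

Together with (1.2), this gives

$$
\Phi(\mu,\rho_t)\le(1-t)\Phi(\mu,\rho_0)+t\Phi(\mu,\rho_1)-\tfrac a2t(1-t)D^2.\tag{2.2}
$$

Fix $\rho_0$. By lower semicontinuity, $\Phi(\mu,\cdot)\ge\Phi(\mu,\rho_0)-1$ on a closed ball of some radius $\delta>0$ about $\rho_0$. Taking $t=\min(1/2,\delta/D)$ in (2.2) gives

$$
\Phi(\mu,\rho_1)-\Phi(\mu,\rho_0)\ge-2-D/\delta+aD^2/4.
$$

Thus $\Phi(\mu,\cdot)$ is bounded below.

By (2.2) with $t=1/2$, every minimizing sequence is Cauchy. Completeness and lower semicontinuity give a unique minimizer. Finally, take $\rho_0=J\mu$ in (2.2), subtract the minimum value, divide by $t$ and let $t\downarrow0$. This gives (2.1). ∎

Fix a constant-speed geodesic $(\mu_s)_{0\le s\le1}$ in $\mathcal C$, of length $L$. Write

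$$
\zeta_s=J\mu_s,\qquad r(s)=W(\mu_s,\zeta_s),\qquad e(s)=\Phi(\mu_s,\zeta_s).
$$

**Lemma 5.** The function $e$ is Lipschitz.

*Proof.* The triangle inequality gives

$$
e(s')\le\Phi(\mu_{s'},\zeta_s)\le e(s)+L|s-s'|\,r(s)+\tfrac12L^2|s-s'|^2.\tag{2.3}
$$

It therefore suffices to bound $r$. By (2.1) and two applications of (2.3),

$$
\tfrac a2W^2(\zeta_0,\zeta_s)\le\Phi(\mu_0,\zeta_s)-e(0)\le L\big(r(0)+r(s)\big)+L^2.
$$

Since $r(s)\le L+r(0)+W(\zeta_0,\zeta_s)$, both $W(\zeta_0,\zeta_s)$ and $r(s)$ are bounded. ∎

Now fix $\sigma\in D(F)$ and put

$$
A(s)=\Phi(\mu_s,\sigma),\qquad k(s)=G_\sigma(\mu_s)=A(s)-e(s).
$$

Both functions are Lipschitz. For each $s$, take a triple $(Y,U_0,U_1)$ as in Lemma 4, with base $\mu_s$ and endpoints $\zeta_s,\sigma$. Glue it along $Y$ to the pair $(Y,V)$ of (G). These random variables are used for one value of $s$ at a time, so no measurability in $s$ is needed.

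**Lemma 6 (gap estimate).** For almost every $s$,

$$
k'(s)=\mathbb E\langle V,U_0-U_1\rangle.\tag{2.4}
$$

Consequently, $\sqrt{2ak}$ is $L$-Lipschitz on $[0,1]$.

*Proof.* Let $s\in(0,1)$ be a point at which both $A$ and $e$ are differentiable. By (T), for small $h$ of either sign,

$$
\begin{aligned}
A(s+h)&\le\tau F(\sigma)+\tfrac12\|U_1-hV\|^2,\\
e(s+h)&\le\Phi(\mu_{s+h},\zeta_s)\le\tau F(\zeta_s)+\tfrac12\|U_0-hV\|^2.
\end{aligned}
$$

Both bounds are equalities at $h=0$. Two differentiable functions that touch at an interior point have the same derivative there. Hence

$$
A'(s)=-\mathbb E\langle V,U_1\rangle,\qquad e'(s)=-\mathbb E\langle V,U_0\rangle,
$$

which proves (2.4).

By Cauchy–Schwarz and (2.1),

$$
|k'(s)|\le L\|U_0-U_1\|\le L\sqrt{2k(s)/a}.
$$

For $\varepsilon>0$, the Lipschitz function $\sqrt{2ak+\varepsilon}$ therefore has derivative at most $L$ in absolute value, almost everywhere. Let $\varepsilon\downarrow0$. ∎

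### Proof of (1.3) on $\mathcal C$

Choose $\sigma=\zeta_0$, so that $k(0)=0$. Lemmas 4 and 6 give

$$
a\,W(\zeta_0,\zeta_1)\le\sqrt{2ak(1)}\le L=W(\mu_0,\mu_1).
$$

### Proof of (1.4) on $\mathcal C$

Put $b=2a-1=1+2\lambda\tau\ge0$. By (1.3), the curve $\zeta$ and the function $r$ are Lipschitz. Fix $t\in(0,1)$ at which both $r'(t)$ and the metric derivative $|\dot\zeta|(t)$ exist. We claim that

$$
b\,|\dot\zeta|(t)^2+r'(t)^2\le L^2.\tag{2.5}
$$

Reversing the geodesic if necessary, we may assume $r'(t)\le0$.

Choose $\sigma=\zeta_t$. At $s=t+h$, with $h>0$, use the random variables above and put $\Delta=U_0-U_1$. Then $W(\zeta_s,\zeta_t)\le\|\Delta\|$. Since $\exp_Y(-hV)\sim\mu_t$ and $\exp_YU_1\sim\zeta_t$, fact (T) also gives

$$
r(t)\le\|U_1+hV\|=\|U_0+hV-\Delta\|\le r(s)+\|hV-\Delta\|.
$$

By (2.4) and (2.1), for almost every small $h>0$,

$$
\begin{aligned}
bW^2(\zeta_s,\zeta_t)+(r(t)-r(s))_+^2
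&\le2a\|\Delta\|^2-2hk'(s)+h^2L^2\\
&\le4k(s)-2hk'(s)+h^2L^2\\
&=h^2\big(L^2-2hq'(h)\big),
\end{aligned}
$$

where $q(h)=k(t+h)/h^2$. The function $q$ is locally Lipschitz for $h>0$. Since $k(t)=0$, Lemma 6 gives $0\le q\le L^2/(2a)$.

After division by $h^2$, the left side tends to the left side of (2.5). If (2.5) failed, there would be $\varepsilon>0$ with $q'(h)\le-\varepsilon/h$ for almost every small $h$. Then $q(h)\to\infty$ as $h\downarrow0$, a contradiction.

Thus (2.5) holds almost everywhere. By the triangle inequality in $\mathbb R^2$,

$$
\big(bW^2(\zeta_0,\zeta_1)+(r(1)-r(0))^2\big)^{1/2}\le\int_0^1\big(b|\dot\zeta|^2+(r')^2\big)^{1/2}dt\le L.
$$

### Passage to $\overline{\mathcal C}$

Let $\mu_n\in\mathcal C$ converge to $\mu$. By (1.3), $J\mu_n$ converges to some $\rho$. Passing to the limit in (2.1) by lower semicontinuity gives

$$
\Phi(\mu,\rho)+\tfrac a2W^2(\rho,\sigma)\le\Phi(\mu,\sigma)\qquad(\sigma\in D(F)).\tag{2.6}
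$$

Hence $\rho$ is the unique minimizer for $\mu$. Both (1.3) and (1.4) pass to the limit. This proves Theorem 1. ∎

**Corollary 7 (inexact JKO steps).** In Theorem 1, suppose that $\overline{\mathcal C}$ contains $D(F)$ and $\mu_0$. If $\Phi(\mu_j,\mu_{j+1})\le\min\Phi(\mu_j,\cdot)+\varepsilon_j$ for all $j$, then

$$
W(\mu_n,J^n\mu_0)\le\sum_{j<n}a^{-(n-1-j)}\sqrt{2\varepsilon_j/a}.
$$

*Proof.* By (2.6), $W(\mu_{j+1},J\mu_j)\le\sqrt{2\varepsilon_j/a}$. Apply (1.3) and induction. ∎

## 3. Proof of Theorem 2

A compact symmetric space has nonnegative sectional curvature, a parallel curvature tensor, and a transitive compact Lie group $\Gamma$ of isometries. These are the only properties we use.

### 3.1. Two concavity properties

For $p\in T_yM$, let $R_p\xi=R(\xi,p)p$ be the Jacobi operator. Then $R_p\ge0$ and $\operatorname{tr}R_p=\mathrm{Ric}(p,p)$. On the open set $\mathcal D_y=\{p:R_p<\pi^2I\}$, define

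$$
S(p)=\frac{\sin\sqrt{R_p}}{\sqrt{R_p}},\qquad j(p)=\det S(p),\qquad H(p)=\sqrt{R_p}\cot\sqrt{R_p}.
$$

In a parallel frame along $s\mapsto\exp_y(sp)$, the Jacobi equation is $Z''+R_pZ=0$, with constant coefficients. Thus $p\in\mathcal D_y$ exactly when this geodesic has no point conjugate to $y$ for $0<s\le1$. In that case

$$
Z(1)=S(p)\big(H(p)Z(0)+Z'(0)\big).\tag{3.1}
$$

In particular, $j(p)$ is the Jacobian of $\exp_y$ at $p$. Before the cut locus, $H(p)$ is the Hessian at $y$ of $\frac12d^2(\cdot,\exp_yp)$.

**Lemma 8.** The set $\mathcal D_y$ is convex. On it, $H$ is concave in the order of symmetric matrices, and $\log j(p)+\frac16\mathrm{Ric}(p,p)$ is concave.

*Proof.* For fixed $z$, the function $p\mapsto\langle R_pz,z\rangle$ is a nonnegative quadratic form, so it is convex. Hence $p\mapsto R_p$ is matrix convex, and $\mathcal D_y$ is convex.

For $c\ge\pi^2$, the function

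$$
\langle(cI-R_p)^{-1}\xi,\xi\rangle=\sup_z\big\{2\langle\xi,z\rangle-c|z|^2+\langle R_pz,z\rangle\big\}
$$

is convex in $p$. The partial fraction expansion of the cotangent gives

$$
H(p)=I-2\sum_{n\ge1}\Big[n^2\pi^2(n^2\pi^2I-R_p)^{-1}-I\Big].
$$

Therefore $H$ is concave.

The function $\beta(B)=-\log\det(I-B)-\operatorname{tr}B$ is convex on $\{0\le B<I\}$. It is also nondecreasing there, because its gradient is $(I-B)^{-1}-I\ge0$. Euler's product for the sine gives

$$
-\log j(p)-\tfrac16\mathrm{Ric}(p,p)=\sum_{n\ge1}\beta\!\left(\frac{R_p}{n^2\pi^2}\right),
$$

and each summand is convex in $p$. ∎

**Remark.** Concavity of $H$ on the injectivity domain is the condition of nonnegative cross-curvature. Lemma 8 therefore shows that every compact symmetric space satisfies this condition, and hence the weak Ma–Trudinger–Wang condition. This was known for spheres and is preserved by products and Riemannian submersions [12]; rank one was treated in [6]. We know of no reference for general rank. On the sphere, the log-concavity of the Jacobian used below is due to Sei [15]. The link between cross-curvature and convexity of the set of potentials is due to Figalli, Kim and McCann [9].

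### 3.2. An area inequality

Let $\varphi:M\to\mathbb R$ be Lipschitz and semiconvex. It has a second-order expansion almost everywhere, and its Alexandrov Hessian $\nabla^2\varphi$ is integrable. Call $\varphi$ *admissible* if, almost everywhere,

$$
\nabla\varphi(y)\in\mathcal D_y,\qquad Q[\varphi]:=\nabla^2\varphi+H(\nabla\varphi)\ge0.
$$

Since $H\le I$, the tensor $Q[\varphi]$ is then integrable. Put

$$
T_\varphi(y)=\exp_y\nabla\varphi(y),\qquad \operatorname{Jac}[\varphi]=j(\nabla\varphi)\det Q[\varphi].
$$

Let $\varphi_0,\varphi_1$ be admissible, let $0<t<1$, and put $\varphi_t=(1-t)\varphi_0+t\varphi_1$. By Lemma 8, $\varphi_t$ is admissible and $Q[\varphi_t]\ge(1-t)Q[\varphi_0]+tQ[\varphi_1]$. Log-concavity of the determinant and the last assertion of Lemma 8 give

$$
\operatorname{Jac}[\varphi_t]\ge\operatorname{Jac}[\varphi_0]^{1-t}\operatorname{Jac}[\varphi_1]^t\exp\!\Big(\frac\kappa6t(1-t)|\nabla\varphi_0-\nabla\varphi_1|^2\Big)\quad\text{a.e.}\tag{3.2}
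$$

**Lemma 9.** If $\varphi$ is admissible, then $(T_\varphi)_\#(\operatorname{Jac}[\varphi]\,m)\le m$.

*Proof.* Let $\eta_\varepsilon\ge0$, $0<\varepsilon<1$, be a smooth approximate identity on $\Gamma$ with respect to Haar measure. Set

$$
\varphi^\varepsilon(y)=(1-\varepsilon)\int_\Gamma\varphi(gy)\,\eta_\varepsilon(g)\,dg.
$$

This function is smooth, because its lift to $\Gamma$ is a convolution with a smooth kernel.

Fix any $y\in M$. The map $g\mapsto gy$ sends normalized Haar measure to $m$. Hence, for almost every $g$, the function $\varphi\circ g$ has a second-order expansion at $y$ and satisfies the admissibility conditions there.

Apply dominated convergence to first differences along geodesics through $y$. Apply Fatou's lemma to symmetric second differences, which are bounded below by semiconvexity. This gives, at $y$,

$$
\nabla\varphi^\varepsilon=(1-\varepsilon)\int\nabla(\varphi\circ g)\,\eta_\varepsilon\,dg,\qquad
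\nabla^2\varphi^\varepsilon\ge(1-\varepsilon)\int\nabla^2(\varphi\circ g)\,\eta_\varepsilon\,dg.
$$

Since $\mathcal D_y$ is convex and contains $0$, we have $\nabla\varphi^\varepsilon(y)\in\mathcal D_y$. Jensen's inequality for $H$, with $H(0)=I$, gives

$$
Q[\varphi^\varepsilon]\ge\varepsilon I+(1-\varepsilon)\int Q[\varphi\circ g]\,\eta_\varepsilon\,dg\ge\varepsilon I\quad\text{everywhere}.\tag{3.3}
$$

By (3.1), the differential of $T_{\varphi^\varepsilon}$ in parallel frames is $S(\nabla\varphi^\varepsilon)Q[\varphi^\varepsilon]$, which is invertible. So $T_{\varphi^\varepsilon}$ is a covering map of the compact connected manifold $M$. It is homotopic to the identity through $\exp(s\nabla\varphi^\varepsilon)$, so it is surjective on $\pi_1$. It is therefore a diffeomorphism. For continuous $\psi\ge0$, it follows that

$$
\int\psi(T_{\varphi^\varepsilon})\operatorname{Jac}[\varphi^\varepsilon]\,dm=\int\psi\,dm.
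$$

The action of $\Gamma$ on $L^1$ tensor fields is strongly continuous. Hence, along a sequence $\varepsilon\downarrow0$ and almost everywhere, $\nabla\varphi^\varepsilon\to\nabla\varphi$ and the integral in (3.3) tends to $Q[\varphi]$. Consequently $T_{\varphi^\varepsilon}\to T_\varphi$ and $\liminf\operatorname{Jac}[\varphi^\varepsilon]\ge\operatorname{Jac}[\varphi]$ almost everywhere. Fatou's lemma completes the proof. ∎

### 3.3. Convexity of the energy

Let $\mathcal C$ be the set of absolutely continuous probability measures. It is dense, and it contains the geodesics between its points [5, §5]. The functional $F$ is proper. It is lower semicontinuous because $\Theta$ is convex, lower semicontinuous and superlinear. It remains to verify (1.2) for a base $\mu=fm$ and endpoints $\rho_i=f_im\in D(F)$.

We use the following results of McCann [13] and of Cordero-Erausquin, McCann and Schmuckenschläger [5, §3, Proposition 4.1, Theorem 4.2].

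* The optimal map from $\mu$ to $\rho_i$ is $T_i=\exp\nabla\varphi_i$, where $-\varphi_i$ is $d^2/2$-concave. In particular, $\varphi_i$ is Lipschitz and semiconvex.
* At $m$-almost every $y$, the vector $\nabla\varphi_i(y)$ is minimizing, $T_i(y)$ is not a cut point of $y$, and $Q[\varphi_i](y)\ge0$. Thus $\varphi_i$ is admissible.
* At $\mu$-almost every point, $0<f=f_i(T_i)\operatorname{Jac}[\varphi_i]$.

Take $Y\sim\mu$ and $U_i=\nabla\varphi_i(Y)$. Then $\rho_t=T_\#\mu$ with $T=T_{\varphi_t}$. By (3.2), the function $\ell=\log(f/\operatorname{Jac}[\varphi_t])$ is defined $\mu$-almost everywhere and satisfies

$$
\ell\le(1-t)\log f_0(T_0)+t\log f_1(T_1)-\frac\kappa6t(1-t)|\nabla\varphi_0-\nabla\varphi_1|^2.\tag{3.4}
$$

Let $\omega=\mathbf 1_{\{f>0\}}\operatorname{Jac}[\varphi_t]\,m$, so that $\mu=e^\ell\omega$. By Lemma 9, $T_\#\omega=wm$ with $0\le w\le1$. Let $z\circ T$ be the conditional expectation of $e^\ell$ given $T$, under the finite measure $\omega$. Then $\rho_t=zw\,m$.

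Convexity and $\Theta(0)=0$ give $\Theta(wz)\le w\Theta(z)$. By the conditional Jensen inequality,

$$
F(\rho_t)\le\int\Theta(z)\,w\,dm\le\int\Theta(e^\ell)\,d\omega=\int\Psi(\ell)\,d\mu.
$$

The function $\Psi$ is convex. It is also nondecreasing, because $\Theta(r)/r$ is nondecreasing. Moreover, $\int\Psi(\log f_i(T_i))\,d\mu=F(\rho_i)$. Hence (3.4) gives (1.2) with $\lambda=0$.

For the entropy, $\Psi$ is the identity. Keeping the last term of (3.4) then gives (1.2) with $\lambda=\kappa/3$. Theorem 2 now follows from Theorem 1. ∎

## 4. Proof of Theorem 3

Write $\operatorname{bar}(\mu)$ for the mean of $\mu$. We show that nonexpansiveness would force $P_p$ to preserve means, and then that it does not preserve them.

**Step 1.** Let $\mu,\nu$ be compactly supported, let $u$ be a unit vector, and let $\nu^R$ be the translate of $\nu$ by $Ru$. Uniformly on the supports,

$$
|y+Ru-x|^p=R^p+pR^{p-1}\langle y-x,u\rangle+O(R^{p-2}).
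$$

Therefore, as $R\to\infty$,

$$
W_p(\mu,\nu^R)-R\longrightarrow\langle\operatorname{bar}(\nu)-\operatorname{bar}(\mu),u\rangle.
$$

The map $P_p$ commutes with translations, and $P_p\delta_0$ is uniform on a centered ball. Suppose that $P_p$ is nonexpansive. Apply the limit to the pairs $(\mu,\delta_0)$ and $(P_p\mu,P_p\delta_0)$, for both $u$ and $-u$. This gives

$$
\operatorname{bar}(P_p\mu)=\operatorname{bar}(\mu)\tag{4.1}
$$

whenever $\mu$ and $P_p\mu$ have compact support.

**Step 2.** Let $B_i$ be the open ball with center $y_i$ and radius $R_i$, where

$$
y_1=0,\qquad y_2=\tfrac52c\,e_1,\qquad R_1=2c,\qquad R_2=c.
$$

Choose $c$ so that $|B_1\cup B_2|=1$. Put $\psi_i(x)=R_i^p-|x-y_i|^p$ and $\psi=\max(0,\psi_1,\psi_2)$, and define

$$
E_1=\{\psi_1>\max(0,\psi_2)\},\qquad E_2=\{\psi_2>\max(0,\psi_1)\}.
$$

The lens $B_1\cap B_2$ lies in the slab $0<x_1<\frac52c$. In this slab, $\psi_1-\psi_2$ is strictly decreasing in $x_1$. Hence $E_1,E_2$ partition $B_1\cup B_2$ up to a null set.

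Let $\mu=|E_1|\delta_{y_1}+|E_2|\delta_{y_2}$. Since $|x-y_i|^p\ge R_i^p-\psi(x)$, every probability density $\rho\le1$ satisfies

$$
W_p^p(\mu,\rho)\ge\sum_i|E_i|R_i^p-\int\psi\,dx.
$$

Equality holds for $\rho=\mathbf 1_{B_1\cup B_2}$, by sending $E_i$ to $y_i$. So this density is $P_p\mu$.

**Step 3.** With $g_i(x)=\frac12(R_i^2-|x-y_i|^2)$, we have

$$
\langle\operatorname{bar}(\mu)-\operatorname{bar}(P_p\mu),e_1\rangle=\sum_i\int_{E_i}\partial_1g_i\,dx.\tag{4.2}
$$

Integrate along lines parallel to $e_1$. A line that misses the lens contributes zero, because $g_i=0$ on $\partial B_i$.

A line that meets the lens passes from $E_1$ to $E_2$ at a single point $z$. There $\psi_1(z)=\psi_2(z)=:s\in(0,R_2^p)$. The contribution of this line is

$$
g_1(z)-g_2(z)=\tfrac12\big(\chi_s(R_1^p)-\chi_s(R_2^p)\big),\qquad\chi_s(v)=v^{2/p}-(v-s)^{2/p}.
$$

The function $\chi_s$ is strictly increasing when $p<2$ and strictly decreasing when $p>2$. All lines meeting the lens therefore contribute with the same strict sign. Thus (4.2) is nonzero, contradicting (4.1). ∎
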